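\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{mathtools}
\usepackage{esint}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Entire solutions and the free boundary]{Taylor expansions, entire solutions and the free boundary in the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in all dimensions, the free boundary points of any given frequency in the thin obstacle problem lie locally in a $C^{1,\alpha}$ manifold, which is $C^{1,1}$ when the frequency is an integer. We also classify all entire solutions with polynomial growth, and show that every solution in a ball is the limit of a canonical sequence of them, which plays the role of its Taylor polynomials. These results come from a new Carleman inequality for the difference of two solutions.
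\end{abstract}

\maketitle

\section{Introduction}
In this paper we describe the free boundary of the thin obstacle problem at points of arbitrary frequency, and we classify the entire solutions with polynomial growth. Both results hold in every dimension $n\ge2$.

By a solution in $B_1\subset\R^n$ we mean a continuous function $u$, even in $x_n$, which is harmonic outside its contact set $Z(u)=\{x_n=0\}\cap\{u=0\}$ and satisfies
$$u\ge0,\qquad u_n\le0\qquad\text{on the thin space }\{x_n=0\}\simeq\R^{n-1}.$$
Here $u_n$ is computed from the side $x_n>0$. Solutions are $C^{1,1/2}$ up to the thin space from either side \cite{AC}. The free boundary $\Gamma(u)$ is the boundary of $Z(u)$ in $\R^{n-1}$. If $u\not\equiv0$ and $x$ lies in the thin space, then
$$N(x,r):=r\int_{B_r(x)}|\nabla u|^2\Big/\int_{\p B_r(x)}u^2$$
is nondecreasing in $r$, and $\lambda(x):=N(x,0^+)$ is the frequency at $x$. The blow-ups of $u$ at $x$, that is, the limits of its normalized rescalings, are $\lambda(x)$-homogeneous solutions.

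Athanasopoulos-Caffarelli-Salsa \cite{ACS} proved these facts, and showed that $\lambda\ge\frac32$ on $\Gamma(u)$ and that $\Gamma(u)$ is a $C^{1,\alpha}$ hypersurface near the points where $\lambda=\frac32$. The points of even frequency are covered by $C^1$ manifolds by Garofalo-Petrosyan \cite{GP}. This was improved to $C^{1,\log}$ by Colombo-Spolaor-Velichkov \cite{CSV}, and to $C^2$ outside a lower dimensional subset by Fern\'andez-Real-Jhaveri \cite{FJ}. For odd frequencies, which do occur on $\Gamma(u)$ \cite{Fe}, Figalli-Ros Oton-Serra \cite{FRS} proved uniqueness of blow-ups and Savin-Yu \cite{SY2} obtained a $C^{1,\alpha}$ covering; see also \cite{CV}.

Much less is known for the other frequencies. Half-space profiles of frequency $\frac72$ in $\R^3$ are treated in \cite{SY3}. In general $\Gamma(u)$ is rectifiable by Focardi-Spadaro \cite{FoS}, and Franceschini-Serra \cite{FSe} covered it by $C^{1,1}$ manifolds outside a set of dimension $n-3$. The exceptional set may contain all the points whose frequency does not occur in the plane. Franceschini-Savin proved that no frequency lies in $(2k,2k+1)$ \cite{FS1}, but that such new frequencies do appear in the intervals $(2k+1,2k+2)$ when $n\ge3$ \cite{FS2}.

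Our first result applies to all frequencies and has no exceptional set.

\begin{thm}\label{T1}
Let $u\not\equiv0$ be a solution in $B_1$, let $x_0$ be a point with $\lambda(x_0)>1$, and let $m$ be the integer part of $\lambda(x_0)$. Set
$$X:=\{\lambda=m\}\quad\text{if }\lambda(x_0)=m,\qquad X:=\{m<\lambda<m+1\}\quad\text{otherwise}.$$
Then, near $x_0$, the set $X$ is contained in a $C^{1,\alpha}$ submanifold of $\R^{n-1}$, and every blow-up at $x_0$ is invariant along the tangent space of this manifold at $x_0$. Here $\alpha=\alpha(n,m)>0$, and $\alpha=1$ if $\lambda(x_0)$ is an integer.
\end{thm}

The manifold has dimension at most $n-2$, and at most $n-3$ if $\lambda(x_0)$ is not a planar frequency. Countably many of these manifolds cover the whole of $\Gamma(u)$. For integer frequencies the proof also shows that the blow-up depends on the point in a locally Lipschitz way.

We turn to entire solutions. For the classical obstacle problem their classification was completed by Eberle-Figalli-Weiss \cite{EFW}. In the thin case, solutions with polynomial growth have been classified when the contact set is compact, by Eberle-Ros Oton-Weiss \cite{ERW} and Eberle-Yu \cite{EY}, and when its complement is bounded, by Fern\'andez-Real-Yu \cite{FY}; see also \cite{K}. We make no assumption on the contact set. For an integer $m\ge1$ let $\cE_m$ be the set of solutions $U$ in $\R^n$ such that, at infinity,
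$$U=O(|x|^m)\quad\text{if $m$ is odd},\qquad U=o(|x|^m)\quad\text{if $m$ is even}.$$

\begin{thm}\label{T2}
For every polynomial $p$ on $\R^{n-1}$ of degree less than $m$ with $p(0)\ne0$, there is exactly one $U\in\cE_m$ such that
$$(U+U_n)(x',0)=p(x')+O(|x'|^m)\qquad\text{as }x'\to0.$$
Up to a translation, every nonzero element of $\cE_m$ is obtained in this way.
\end{thm}

Thus $\cE_m$ is a family with exactly $\binom{m+n-2}{n-1}$ parameters. Its elements do for solutions what harmonic polynomials do for harmonic functions, even at free boundary points.

\begin{thm}\label{T3}
Let $u$ be a solution in $B_1$. For each $m\ge1$ there is a unique $U_m\in\cE_m$ such that $u-U_m=O(|x|^m)$ at the origin and all limits of $r^{-m}(u-U_m)(r\,\cdot)$ as $r\to0$ are harmonic in $\R^n$. Moreover $U_m\to u$ locally uniformly in $B_1$, and
$$\limsup_{m\to\infty}\|u-U_m\|_{L^\infty(B_r)}^{1/m}\le r\qquad\text{for all }r<1.$$
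\end{thm}

We do not prove that blow-ups of non-integer frequency are unique. Theorem \ref{T3} reduces this question to the family $\cE_m$, since $u$ and $U_m$ have the same blow-ups at $0$ when $m>\lambda(0)$.

All three theorems rest on the study of the difference $w$ of two solutions. It satisfies only $w\,w_n\ge0$ on the thin space, and Almgren's formula is not available for it. We show that a substitute holds at the integers. Write
$$\|w\|_{x,r}:=\Big(\fint_{B_r(x)}w^2\Big)^{1/2},\qquad\|w\|_r:=\|w\|_{0,r}.$$

\begin{thm}\label{T4}
Let $w\in L^2(B_1)$ be the difference of two solutions, or a tangential derivative of a solution. For every integer $m\ge1$ and $0<\rho\le r\le R\le1$,
\begin{equation}\label{three}
\frac{\|w\|_r}{r^m}\le C(n,m)\Big(\frac{\|w\|_\rho}{\rho^m}+\frac{\|w\|_R}{R^m}\Big).
\end{equation}
If $w\not\equiv0$, then $\|w\|_{2r}\le K\|w\|_r$ for $r\le\frac1{100}$, with $K$ depending only on $n$ and $\|w\|_1/\|w\|_{1/100}$. In particular, two solutions that agree to infinite order at a point coincide.
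\end{thm}

The key point is that the antipodal correlation
$$(-1)^m\,r^{-2m}\fint_{\p B_r}w(x)\,w(-x)$$
is almost increasing in $r$. This is the content of a Carleman inequality with integer exponent. Its proof extends to complex homogeneities, and to non-radial modes, the alternation of signs between consecutive integers found in \cite{FS1}. Mellin symbols have been used before to study weighted positivity of fractional Laplacians, see \cite{Ei}. For unique continuation under Robin conditions with rough coefficients see \cite{Li}; here only the sign of $w\,w_n$ matters.

\section{Proof of Theorem \ref{T4}}

Let $\cW(B_R)$ be the class of functions $w\in H^1_{loc}(B_R)$ which are even in $x_n$, harmonic in $\{x_n\ne0\}$, and satisfy
$$\int\nabla w\cdot\nabla(\zeta w)\le0\qquad\text{for all Lipschitz $\zeta\ge0$ with compact support.}$$
This is the weak form of $w\,w_n\ge0$. It implies that $w^2$ is subharmonic. So $\|w\|_r$ is nondecreasing, is bounded by the $L^2$ mean on $\p B_r$, and controls $\sup_{B_{r/2}}|w|$. It also implies Caccioppoli's inequality. Hence a sequence in $\cW$ which is bounded in $L^2_{loc}$ has a subsequence converging to an element of $\cW$, strongly in $L^2_{loc}$ and weakly in $H^1_{loc}$. The class contains the differences of solutions, and therefore also $\p_eu$ for $e\in\R^{n-1}$ and $x\cdot\nabla u-mu$. We prove Theorem \ref{T4} for all $w\in\cW(B_1)\cap L^2(B_1)$.

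Let $S^+$ be the upper half of the unit sphere, $\Sigma$ its boundary and $\nu$ the outer normal. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(S^+)$. Fix an integer $m\ge1$ and set
$$\gamma:=2m+n-2,\qquad\mu:=m(m+n-2),$$
$$E(y):=\|\nabla y\|^2-\mu\|y\|^2,\qquad(Jy)(\theta',\theta_n):=(-1)^my(-\theta',\theta_n).$$
Let $\cN_m$ and $\cD_m$ be the spaces of $m$-homogeneous harmonic polynomials on $\{x_n\ge0\}$ with zero Neumann and zero Dirichlet data, respectively. We extend them evenly, and identify them with their restrictions to $S^+$. Notice that $J=1$ on $\cN_m$ and $J=-1$ on $\cD_m$.

To a function $w$ we associate $v(t,\theta):=e^{-mt}w(e^t\theta)$ on the cylinder $\cC:=\R\times S^+$. Then $\triangle w=e^{(m-2)t}Lv$, where
$$Lv:=v_{tt}+\gamma v_t+\triangle_Sv+\mu v.$$
If $v\in H^1_{loc}$ and $Lv=g\in L^2_{loc}$ in the interior of $\cC$, we define $v_\nu$ weakly by
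$$\int_{\p\cC}\phi\,v_\nu:=\int_\cC\nabla v\cdot\nabla\phi-\gamma v_t\phi-\mu v\phi+g\phi .$$
The condition defining $\cW$ becomes
\begin{equation}\label{sign}
\int_{\p\cC}\zeta\,v\,v_\nu\le0\qquad\text{for all Lipschitz $\zeta\ge0$ with compact support.}
\end{equation}
It is preserved when $v$ is multiplied by a smooth function of $t$, and when $v$ and $g$ converge weakly in $H^1_{loc}$ and $L^2_{loc}$. With $\zeta=\eta(t)^2$ it gives
\begin{equation}\label{cacc}
\int_\cC\eta^2|\nabla v|^2\le C\int_\cC(\gamma^2\eta^2+\eta'^2)v^2+\eta^2g^2 .
\end{equation}

We need the following two lemmas, which are proved at the end of the section.

\begin{lem}\label{sphere}
Let $z=m+i\xi$ with $\xi\in\R$, and let $y\in H^1(S^+;\mathbb C)$ solve the equation $\triangle_Sy+z(z+n-2)y=0$ in the interior of $S^+$. Then $E(y)\ge0$.

If $\xi=0$, and $y$ is real and satisfies \eqref{sign} as a function on $\cC$, then $y\in\cN_m\cup\cD_m$.
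\end{lem}

\begin{lem}\label{carl}
If $v\in H^1(\cC)$ and $g=Lv\in L^2(\cC)$, then
$$\frac14\int_\cC v_t^2\le\int_{\p\cC}v\,v_\nu-\int_\cC g\,Jv+10\int_\cC g^2 .$$
\end{lem}

Assume that $Lv=g$ and that \eqref{sign} holds, and set
$$I(t):=\langle v(t),Jv(t)\rangle .$$
Let $\psi(t)$ be a smooth cutoff which rises from $0$ to $1$ on one interval, falls back to $0$ on a later one, and is constant elsewhere. We always take these intervals of length $\ell\ge1$ (not necessarily the same), with $|\psi'|\le2/\ell$ and $|\psi''|\le C/\ell^2$ on them. We have $L(\psi v)=\psi g+2\psi'v_t+(\psi''+\gamma\psi')v$, and since $I'=2\langle v_t,Jv\rangle$,
$$\int_\cC L(\psi v)\,J(\psi v)=\int\psi^2\langle g,Jv\rangle+(\gamma\psi\psi'-\psi'^2)I\,dt .$$
Lemma \ref{carl} for $\psi v$, and \eqref{cacc} with $\eta=\psi'$, give
\begin{multline}\label{cut}
\frac14\int_\cC(\psi v)_t^2+\gamma\int\psi\psi'I\,dt\\
\le C\int(\gamma^2\psi'^2+\psi''^2)\|v\|^2dt+C\int_{\operatorname{supp}\psi}\big(\|g\|\|v\|+\|g\|^2\big)dt,
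\end{multline}
with $C$ an absolute constant.

We first prove the doubling inequality. Here $g=0$. Let $\psi$ rise on $[s-1,s]$, with $s\le-4$, and fall on $[-2,-1]$. The $L^2$ norm of $(\psi v)_t$ controls $\|v(s+1)\|$ and $\|v(-3)\|$, so \eqref{cut} yields
$$e^{-m(s+1)}\|w\|_{e^{s+1}}+e^{3m}\|w\|_{e^{-3}}\le C(n)\gamma\big(e^{-m(s-1)}\|w\|_{e^s}+e^{2m}\|w\|_1\big).$$
If $w\not\equiv0$ then $\|w\|_{1/100}>0$ by analyticity. Choose $m$ so that $C(n)\gamma e^{-m}\|w\|_1\le\|w\|_{1/100}$. The last term is absorbed, and $\|w\|_{e^{s+1}}\le C(n)\gamma e^{2m}\|w\|_{e^s}$, as claimed.

Now let $m$ be arbitrary. We call $v$ \emph{admissible} if it satisfies \eqref{sign} on all of $\cC$, $\|v(t)\|$ is bounded, $g=Lv\in L^2(\cC)$ has compact support, and
$$\liminf_{t\to-\infty}I\ge0\ge\limsup_{t\to+\infty}I .$$
For such $v$ put $\Theta:=\int(\|g\|\|v\|+\|g\|^2)\,dt$. A rise on $[-2\ell,-\ell]$, or a fall on $[\ell,2\ell]$, can be discarded from \eqref{cut} as $\ell\to\infty$. Using both we find
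\begin{equation}\label{vt}
\int_\cC v_t^2\le C\Theta .
\end{equation}
Using one of them, and letting $\psi$ rise or fall on a given interval $A$ of length $\ell$, we find
\begin{equation}\label{I}
\min_AI\le\frac{C\gamma}\ell\max_A\|v\|^2+C\Theta,\qquad-\max_AI\le\frac{C\gamma}\ell\max_A\|v\|^2+C\Theta .
\end{equation}
As $I$ is continuous, $\min_A|I|$ obeys the same bound. The term $\Theta$ can be omitted from the first inequality if $A$ lies to the right of the support of $g$, and from the second if $A$ lies to its left.

We claim that every admissible $v$ satisfies
\begin{equation}\label{sup}
\sup_t\|v(t)\|\le C(n,m)\Big(\int\|g\|\,dt+\|g\|_{L^2(\cC)}\Big).
\end{equation}
Otherwise, after translations in $t$, there are admissible $v_k$ with $\sup_t\|v_k\|=1$, $\|v_k(0)\|\ge\frac12$ and $\Theta_k\to0$. By \eqref{cacc} and \eqref{vt}, along a subsequence $v_k(t)\to y$ in $L^2(S^+)$, locally uniformly in $t$, with $y$ independent of $t$. Lemma \ref{sphere} gives $y\in\cN_m\cup\cD_m$. Thus $|I_k|\to\|y\|^2\ge\frac14$ uniformly on $[0,\ell]$, which contradicts \eqref{I} for $\ell$ large.

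To prove \eqref{three} we may assume $r\le e^{-2}R$. Let $\psi$ rise on $[\log\rho-2,\log\rho-1]$ and fall on $[\log R-2,\log R-1]$. Then $\psi v$ is admissible, and by \eqref{cacc} the norms of $L(\psi v)$ in \eqref{sup} are bounded by the right side of \eqref{three}. This proves Theorem \ref{T4}.

If $r^{-m}w(r\,\cdot)$ converges to an element of $\cN_m$ as $r\to0$, the rise is not needed for admissibility. In this case we get the stronger estimate
\begin{equation}\label{two}
r^{-m}\|w\|_r\le CR^{-m}\|w\|_R\qquad\text{for all }r\le R\le1.
\end{equation}

\begin{proof}[Proof of Lemma \ref{sphere}]
Write $\theta=(\omega\sin\varphi,\cos\varphi)$ with $\omega\in\Sigma$, and expand $y=\sum y_j$ in spherical harmonics of degree $j$ in $\omega$. Then $E(y)=\sum E(y_j)$. The even reflection of $y_j$ contains only spherical harmonics of degree at least $j$ in $\theta$. So $E(y_j)\ge0$ for $j\ge m$, with strict inequality if $j>m$ and $y_j\ne0$.

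Since $y_j$ is smooth at the pole, it is given by a hypergeometric function:
$$y_j=(\sin\varphi)^jF(\cos\varphi)Y_j(\omega),\qquad F(s)={}_2F_1\big(a,b;\tfrac{a+b+1}2;\tfrac{1-s}2\big),$$
where $a=j-z$ and $b=j+z+n-2$. Gauss's second summation formula gives
\begin{equation}\label{gauss}
F(0)=\frac{\sqrt\pi\,\Gamma(j+\frac{n-1}2)}{\Gamma(\frac{a+1}2)\Gamma(\frac{b+1}2)},\qquad-F'(0)=\frac{2\sqrt\pi\,\Gamma(j+\frac{n-1}2)}{\Gamma(\frac a2)\Gamma(\frac b2)} .
\end{equation}

Suppose $\xi=0$. For $j\le m$, $F$ is a Gegenbauer polynomial and $y_j\in\cN_m\cup\cD_m$, so $E(y_j)=0$. If \eqref{sign} holds then $E(y)\le0$, hence $y=P+Q$ with $P\in\cN_m$ and $Q\in\cD_m$. Moreover $PQ_\nu\le0$ on $\Sigma$. This product is an odd polynomial, so it vanishes, and $P=0$ or $Q=0$.

It remains to treat $j<m$ and, by conjugation, $\xi>0$. On $\Sigma$ we have $(y_j)_\nu=\tau y_j$ with $\tau=-F'(0)/F(0)$. By \eqref{gauss} and Euler's product, $\tau$ is a limit of positive multiples of
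$$\prod_{k=0}^K\frac{(a+2k)(b+2k)}{(a+2k+1)(b+2k+1)} .$$
Therefore $\arg\tau=-A(j-m)+A(j+m+n-2)$, where for $c\in\mathbb Z$
$$A(c):=\sum_{k\ge0}\int_{c+2k}^{c+2k+1}\frac{\xi\,ds}{s^2+\xi^2}.$$
The reflection $s\mapsto-s$ exchanges $\bigcup_{k\in\mathbb Z}[c+2k,c+2k+1]$ with its complement, so $A(c)+A(1-c)=\frac\pi2$. This is where we use that $m$ is an integer. We obtain
$$\arg\tau=-\tfrac\pi2+\vartheta,\qquad\vartheta:=A(m-j+1)+A(m+j+n-2).$$
Both arguments of $A$ lie in $[1,\gamma]$. As the integrand decreases on $s>0$, we have $\frac12\arctan\frac\xi c\le A(c)<\frac\pi4$ for $c\ge1$. Thus $\arctan\frac\xi\gamma\le\vartheta<\frac\pi2$, and so $\operatorname{Re}\tau\ge-\frac\xi\gamma\operatorname{Im}\tau$.

Finally $z(z+n-2)=\mu-\xi^2+i\gamma\xi$, and an integration by parts gives
$$\tau\int_\Sigma|y_j|^2=E(y_j)+\xi^2\|y_j\|^2-i\gamma\xi\|y_j\|^2 .$$
The inequality for $\tau$ now says precisely that $E(y_j)\ge0$.
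\end{proof}

\begin{proof}[Proof of Lemma \ref{carl}]
Let $\cQ(v):=\int_\cC|\nabla v|^2-\mu v^2$, so that $\int_{\p\cC}vv_\nu=\cQ(v)+\int_\cC gv$. All terms split along the two eigenspaces of $J$, so we may assume $Jv=\pm v$.

We solve $Lv_0=g$ with $Jv_0=\pm v_0$, imposing the Dirichlet condition in the case $+$ and the Neumann condition in the case $-$. In both cases the eigenfunctions on $S^+$ with this symmetry have degree $k\not\equiv m$ mod $2$. After a Fourier transform in $t$, $L$ acts on them as multiplication by $(z-k)(z+k+n-2)$, where $z=m+i\xi$. This has modulus at least $\frac\gamma2\sqrt{1+\xi^2}$ and grows quadratically. Hence $v_0\in H^1(\cC)$ exists, and in $L^2(\cC)$ both $v_0$ and $\p_tv_0$ have norm at most $\frac2\gamma\|g\|_{L^2}\le\|g\|_{L^2}$.

The function $v_1:=v-v_0$ solves $Lv_1=0$. Applying Lemma \ref{sphere} to its Fourier transform we get $\cQ(v_1)\ge\int_\cC(\p_tv_1)^2$. We also have $\cQ(v_0)=-\int gv_0$, and for the associated bilinear form
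$$\cQ(v_0,v_1)=\gamma\int v_0\,\p_tv_1\quad\text{(case $+$)},\qquad\cQ(v_0,v_1)=-\gamma\int v_0\,\p_tv_1-\int gv_1\quad\text{(case $-$)}.$$
Here we tested the equation of $v_1$ with $v_0$, respectively that of $v_0$ with $v_1$. In both cases
\begin{align*}
\int_{\p\cC}vv_\nu-\int g\,Jv&=\cQ(v_1)\pm\Big(2\gamma\int v_0\,\p_tv_1-\int gv_0\Big)\\
&\ge\frac12\int(\p_tv_1)^2-9\int g^2\ge\frac14\int v_t^2-10\int g^2 .\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{T1}}

We use two known facts. First, if $\lambda(x)=m$ is an integer, then $r^{-m}u(x+r\,\cdot)$ converges to a nonzero function $P_x$, locally in $C^1$ on each side of the thin space. It belongs to $\cN_m$ if $m$ is even \cite{GP}, and to $\cD_m$ if $m$ is odd \cite{FRS,CV}. Second, there is $\delta=\delta(n,m)>0$ such that all frequencies in $(m,m+1)$ lie in $[m+2\delta,m+1-2\delta]$, see \cite{CSV} and \cite[Theorem 4.1]{SY1}.

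We take $x_0=0$. After rescaling, $u$ is a solution in $B_4$ with $|\nabla u|\le1$, and we replace $X$ by its intersection with a small ball around $0$. If $\lambda(0)$ is not an integer we may also assume that
\begin{equation}\label{pinch}
m+\delta\le N(x,r)\le m+1-\delta\qquad\text{for }r\le1
\end{equation}
at every $x\in X$. We write $B_r'$ for balls in $\R^{n-1}$.

The following three lemmas are proved at the end of the section. The first two serve for odd frequencies. Lemma \ref{rate} is the rate of convergence of \cite{SY2}; we include a short proof because we need uniform constants. Lemma \ref{ann} is a three annuli lemma in the spirit of \cite{Si}.

\begin{lem}\label{dir}
Let $w\in\cW(B_1)$ be bounded and continuous. Assume that $r^{-m}w(r\,\cdot)\to Q\in\cD_m$ as $r\to0$, and that $|\{w\ne0\}\cap B_r'|\le Ar^{n-1+\beta}$ for $r\le1$, with $\beta>0$. Then \eqref{two} holds with $C=C(n,m,A,\beta)$.
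\end{lem}

\begin{lem}\label{rate}
Let $u$ be a solution in $B_2$ with $|\nabla u|\le1$ and $\lambda(0)=m$ odd. Then $\|u-P_0\|_r\le Cr^{m+\beta}$ for $r\le1$, with $C,\beta>0$ depending only on $n$ and $m$.
\end{lem}

\begin{lem}\label{ann}
Given $\eta>0$ there is $\sigma=\sigma(n,m,\eta)\in(0,\frac14]$ with the following property. If $u$ is a solution in $B_2$ which satisfies \eqref{pinch} at $x=0$, then every tangential derivative $w$ of $u$ satisfies
$$\sigma^{-m}\|w\|_\sigma\le\eta\big(\|w\|_1+\sigma^{-2m}\|w\|_{\sigma^2}\big).$$
\end{lem}

\emph{Step 1: translations.} We claim that
\begin{equation}\label{transl}
\|u(x+\cdot)-u(y+\cdot)\|_r\le C|x-y|\,r^m\qquad\text{for }x,y\in X,\ r\le1 .
\end{equation}
This is clear for $r=1$. If $\lambda(0)$ is not an integer, the difference vanishes to order greater than $m$, and \eqref{two} applies. If $\lambda(0)$ is even, \eqref{two} applies since $P_x-P_y\in\cN_m$.

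Let $\lambda(0)$ be odd. By Lemma \ref{rate}, $P_x$ is continuous on $X$, so we may assume $\|P_x\|\ge c>0$. By the same lemma and interpolation with the $C^{1,1/2}$ estimate, $r^{-m}u(x+r\,\cdot)$ differs from $P_x$ by a positive power of $r$ in $C^1(B_1\cap\{x_n\ge0\})$. On the thin space $u_n=0$ wherever $u>0$. So the rescaled positivity set lies in a small sublevel set of the polynomial $\p_nP_x$, and for some $A,\beta>0$
\begin{equation}\label{thin}
|\{u>0\}\cap B_r'(x)|\le Ar^{n-1+\beta}\qquad\text{for }x\in X,\ r\le1 .
\end{equation}
Now \eqref{transl} follows from Lemma \ref{dir}.

\emph{Step 2: chords.} Let $x\ne y$ in $X$, $h=|x-y|$ and $e=(y-x)/h$. We claim that
\begin{equation}\label{chord}
\|\p_eu\|_{x,r}\le Cr^m\qquad\text{for }h\le r\le1 .
\end{equation}
The quotient $(u(\cdot+he)-u)/h$ is an average of translates of $\p_eu$ by at most $h$. By \eqref{transl} and Caccioppoli's inequality for $\p_eu$,
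$$\|\p_eu\|_{x,r}\le Cr^m+C\frac hr\|\p_eu\|_{x,2r}\qquad\text{for }2h\le r\le1 .$$
So $f(r):=r^{-m}\|\p_eu\|_{x,r}$ satisfies $f(r)\le C+\frac12f(2r)$ for $Kh\le r\le1$, with $K$ large. Since $f\le1$ on $[1,2]$, we get \eqref{chord} for $r\ge Kh$. The remaining range follows by monotonicity.

\emph{Step 3: integer frequency.} Here $m\ge2$. The rescalings of degree $m-1$ of $\p_eu(x+\cdot)$ converge to $\p_eP_x$, which belongs to $\cN_{m-1}$ or $\cD_{m-1}$. Also $\p_eu=0$ on $Z(u)$. So \eqref{two} holds for this function with exponent $m-1$, in the second case by Lemma \ref{dir} and \eqref{thin}. Take $R=h$, let $r\to0$ and use \eqref{chord}. Together with \eqref{transl} this gives
$$\|P_x-P_y\|\le C|x-y|,\qquad\|\p_{y-x}P_x\|\le C|x-y|^2\qquad\text{for }x,y\in X.$$
We conclude as in \cite{GP}. By Whitney's extension theorem there is a $C^{1,1}$ map on $\R^{n-1}$ which vanishes on $X$, and whose differential at $x\in X$ is $e\mapsto\p_eP_x$. Project it onto the range of its differential at $0$. Near $0$ the zero set of the resulting map is a $C^{1,1}$ manifold which contains $X$, with tangent space $\{e:\p_eP_0=0\}$.

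\emph{Step 4: non-integer frequency.} There is now no $P_x$ at our disposal, and we build the Whitney field scale by scale. With $\sigma$ as in Lemma \ref{ann} and $r_k:=\sigma^k$, define Euclidean norms on $\R^{n-1}$ by
$$[e]_{x,k}^2:=|e|^2+s_k^2,\qquad s_k:=r_k^{-m}\|\p_eu\|_{x,r_k}.$$
For $x,y\in X$ with $|x-y|\le r_k$ we have
\begin{equation}\label{norms}
[e]_{x,k}\le C_0[e]_{y,k},\qquad[y-x]_{x,k}\le C|x-y| .
\end{equation}
The first inequality follows from \eqref{three} at $y$ with radii $r_k,2r_k,2$, so $C_0\ge1$ depends only on $n$ and $m$. The second one is \eqref{chord}.

Fix $\eta:=1/(8C_0^2)$. Lemma \ref{ann} gives $s_k\le\eta(s_{k-1}+s_{k+1})$, and by induction $s_k\le s_0+2\eta s_{k+1}$. Since $s_0\le|e|$,
\begin{equation}\label{next}
[e]_{x,k}\le2|e|+2\eta\,[e]_{x,k+1}.
\end{equation}

Let $V:=\{e:\sup_k[e]_{0,k}<\infty\}$. For $e\in V$ we have $\|\p_eu\|_r\le Cr^m$, while $\|u\|_r\ge cr^{m+1-\delta}$ by \eqref{pinch}. Hence all blow-ups at $0$ are invariant along $V$.

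By \eqref{next}, once $[e]_{0,k}$ exceeds $4|e|$ it at least doubles at each later step. By compactness, $[e]_{0,k}\to\infty$ uniformly on the unit sphere of $V^\perp$. So, given $\eps>0$, for some $k_0$ there are $\dim V^\perp$ orthonormal principal directions $q$ of $[\cdot]_{0,k_0}$ with $[q]_{0,k_0}\ge C_0/\eps$. We fix one of them and restrict $X$ to $B_{r_{k_0}/2}$. Starting from $q_{k_0}\equiv q$, we construct $q_k:X\to\R^{n-1}$ with
\begin{equation}\label{ind}
|q_k(x)\cdot e|\le\eps_k[e]_{x,k}\quad\text{for all }e,\qquad\eps_k:=2^{k_0-k}\eps .
\end{equation}
For $k=k_0$ this holds by \eqref{norms}.

Given $q_k$, choose a maximal $\frac12r_{k+1}$-separated set $\{x_i\}\subset X$. Take a partition of unity $\phi_i$ on $X$, with $\phi_i$ supported in $B_{r_{k+1}}(x_i)$ and $\sum_i|\phi_i(x)-\phi_i(y)|\le C|x-y|/r_{k+1}$. Let $T_i$ be the orthogonal projection onto the span of the principal directions of $[\cdot]_{x_i,k+1}$ on which this norm is at least $\eta^{-1}|\cdot|$. Set
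$$q_{k+1}(x):=\sum_i\phi_i(x)\,T_iq_k(x).$$
If $|x-x_i|\le r_k$, then $|q_k(x)\cdot e|\le C_0\eps_k(2|e|+2\eta[e]_{x_i,k+1})$ by \eqref{norms}--\eqref{ind}. Applying this to $T_ie$ and to $e-T_ie$ we get
$$|T_iq_k(x)\cdot e|\le4\eta C_0\eps_k[e]_{x_i,k+1},\qquad|T_iq_k(x)-q_k(x)|\le4C_0\eps_k .$$
The first bound and \eqref{norms} give \eqref{ind} for $k+1$, since $4\eta C_0^2=\frac12$. The second one gives $|q_{k+1}-q_k|\le4C_0\eps_k$. Moreover $q_{k+1}(x)-q_{k+1}(y)$ equals
$$\sum_i\phi_i(x)T_i\big(q_k(x)-q_k(y)\big)+\sum_i\big(\phi_i(x)-\phi_i(y)\big)\big(T_iq_k(y)-q_k(y)\big),$$
so for $|x-y|\le r_{k+1}$
$$|q_{k+1}(x)-q_{k+1}(y)|\le|q_k(x)-q_k(y)|+C\eps_k|x-y|/r_{k+1}.$$

Thus $q_k\to q_\infty$ with $|q_\infty-q_k|\le8C_0\eps_k$. Let $r_{k+1}<|x-y|\le r_k$. Summing the last inequality and using $\sigma\le\frac14$ we find $|q_k(x)-q_k(y)|\le C\eps_k$. Also $|q_k(x)\cdot(y-x)|\le C\eps_k|x-y|$ by \eqref{ind} and \eqref{norms}. Defining $\alpha$ by $\sigma^\alpha=\frac12$, we conclude that
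$$|q_\infty(x)-q_\infty(y)|\le C|x-y|^\alpha,\qquad|q_\infty(x)\cdot(y-x)|\le C|x-y|^{1+\alpha}.$$
Whitney's theorem provides a $C^{1,\alpha}$ function which vanishes on $X$ and has gradient $q_\infty$ there. We obtain one such function for each $q$. For $\eps$ small their gradients at $0$ are linearly independent, and by \eqref{ind} they are orthogonal to $V$. Near $0$ their common zero set is a $C^{1,\alpha}$ manifold which contains $X$, with tangent space $V$. Theorem \ref{T1} is proved.

\begin{proof}[Proof of Lemma \ref{dir}]
Let $M:=R^{-m}\|w\|_R$. Letting $\rho\to0$ in \eqref{three} we get $r^{-m}\|w\|_r\le C(\|Q\|+M)$ for $r\le R$. It is thus enough to show $\|Q\|\le CM$, and for this we may assume that $R$ is small. The function $f(t):=\langle v(t),Q\rangle$ satisfies
$$f''+\gamma f'=\int_\Sigma v\,Q_\nu .$$
For $t\le\log R-1$ we have $|v|\le C(\|Q\|+M)$ pointwise. By the assumption on $\{w\ne0\}$, the $L^1$ norm of the right side on this half-line is at most $CR^\beta\|Q\|(\|Q\|+M)$. In particular $f'+\gamma f$ has a limit at $-\infty$, and it equals $\gamma\|Q\|^2$ because $f\to\|Q\|^2$. Integrating $f'+\gamma f$ over $[\log R-2,\log R-1]$ we obtain
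$$\gamma\|Q\|^2\le CM\|Q\|+CR^\beta\|Q\|(\|Q\|+M),$$
and the claim follows.
\end{proof}

For Lemma \ref{rate}, and again in the next section, we use the argument of \cite{FS1} with a right hand side. Let $y\in C^1(S^+)$ satisfy
\begin{equation}\label{y}
\triangle_Sy+\mu y=h\in L^2(S^+),\qquad y\ge0,\quad y_\nu\ge0\quad\text{on }\Sigma .
\end{equation}
Test the equation with the zonal harmonic of degree $m$ which equals $1$ at $e_n$. It is bounded by $1$, and its Cauchy data on $\Sigma$ are the constants \eqref{gauss} with $j=0$, $z=m$. One of them vanishes and the other has modulus at least $c(n)m^{-n/2}$. So $\int_\Sigma y_\nu$ for even $m$, and $\int_\Sigma y$ for odd $m$, is at most $C(n)m^{n/2}\|h\|$. By Green's formula,
\begin{equation}\label{zonal}
|\langle y,\triangle_S\Phi+\mu\Phi\rangle|\le C(n)m^{n/2}\|h\|\,\|\Phi\|_{C^1}
\end{equation}
for all $\Phi\in C^1\cap H^2$ with $\Phi_\nu=0$ on $\Sigma$ if $m$ is even, and $\Phi=0$ on $\Sigma$ if $m$ is odd.

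\begin{proof}[Proof of Lemma \ref{rate}]
Let $v$ be associated to $u$. The Weiss energy $W(t):=\langle v,v_t\rangle$ is nonnegative and satisfies $W'=2\|v_t\|^2$, see \cite{GP}. For almost every $t$, $y=v(t)$ satisfies \eqref{y} with $h=-v_{tt}-\gamma v_t$. Since $y\,y_\nu=0$ on $\Sigma$,
$$E(y)=-\langle h,y\rangle=\|v_t\|^2+\gamma W .$$
Write $y=Q+\tilde y$, with $Q$ the $L^2$ projection of $y$ onto $\cD_m$. The Dirichlet problem for $\triangle_S+\mu$ with bounded data orthogonal to $\cD_m$ is solvable with a $C^1$ estimate. So \eqref{zonal} gives $\|\tilde y\|_{L^1}\le C\|h\|$ by duality. On the other hand $E(y)=E(\tilde y)-2\langle h,Q\rangle$. Combining this with $E(y)=-\langle h,y\rangle$, and interpolating $L^2$ between $L^1$ and $H^1$, we find
$$\gamma W\le E(y)=-E(\tilde y)-2\langle h,\tilde y\rangle\le C\|\tilde y\|_{L^1}^2+\|h\|^2\le C\|h\|^2 .$$
As $x\cdot\nabla u-mu\in\cW$, the inequality \eqref{cacc} applies to $v_t$. Hence
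$$W(t-1)\le C\int_t^{t+1}\|h\|^2\le C\int_{t-1}^{t+2}\|v_t\|^2\le C\big(W(t+2)-W(t-1)\big).$$
It follows that $2\int_{-\infty}^t\|v_t\|^2\le W(t)\le Ce^{2\beta t}$ for $t\le0$, and so $\|v(t)-P_0\|\le Ce^{\beta t}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ann}]
Suppose that there are $\sigma_k\to0$ and solutions $u_k$, with tangential derivatives $w_k$, such that
$$\|w_k\|_1+\sigma_k^{-2m}\|w_k\|_{\sigma_k^2}=1,\qquad\sigma_k^{-m}\|w_k\|_{\sigma_k}>\eta .$$
By \eqref{three} and \eqref{cut}, $\|v_k(t)\|$ and $\int\|\p_tv_k\|^2dt$ are uniformly bounded on $[2\log\sigma_k,-2]$. So we can choose $R_k\in(\sigma_k^{2/3},\sigma_k^{1/3})$ such that $\p_tv_k(\log R_k+\cdot)\to0$ in $L^2_{loc}$. By Lemma \ref{sphere}, a subsequence of $R_k^{-m}w_k(R_k\,\cdot)$ converges to some $w\in\cN_m\cup\cD_m$.

Along a further subsequence, the normalized functions $u_k(R_k\,\cdot)$ converge in $C^1_{loc}$, on each side of the thin space, to an entire solution which satisfies \eqref{pinch} at $0$. Its frequency is not an integer, so it is not harmonic and it does not vanish on the whole thin space. Thus it is positive on some thin ball, and its normal derivative is negative on another. Then $w$ is harmonic across the first ball and vanishes on the second, which forces $w=0$.

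We have shown that $R_k^{-m}\|w_k\|_{R_k}\to0$. In the same way $\rho_k^{-m}\|w_k\|_{\rho_k}\to0$ for some $\rho_k\in(\sigma_k^{5/3},\sigma_k^{4/3})$. This contradicts \eqref{three} with radii $\rho_k,\sigma_k,R_k$.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}

Let $U=O(|x|^m)$ be an entire solution. Then $N(0,R)\le m$ for all $R$, so the norm $\|v(t)\|$ of the associated function is nonincreasing and has a limit at $+\infty$. Hence the limits of $R^{-m}U(R\,\cdot)$ as $R\to\infty$ are $m$-homogeneous solutions, and by Lemma \ref{sphere} they lie in $\cN_m\cup\cD_m$. By parity, there are no nonzero solutions in $\cN_m$ for odd $m$, or in $\cD_m$ for even $m$. Therefore $U\in\cE_m$ if and only if all these limits lie in $\cD_m$.

\emph{Step 1: uniqueness of $U_m$.} The difference of two candidates belongs to $\cW(\R^n)$ and is bounded by $C|x|^m$. The limits of its rescalings lie in $\cN_m$ at the origin and in $\cD_m$ at infinity. So the associated $v$ is admissible with $g=0$, and it vanishes by \eqref{sup}.

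\emph{Step 2: existence of $U_m$.} Following Minty \cite{Mi}, we write the conditions $V\ge0$, $V_\nu\ge0$, $VV_\nu=0$ as the single equation $V_\nu+V=|V_\nu-V|$.

Fix $\eps\in(0,\frac12)$ and a smooth radial cutoff $\chi\ge0$, equal to $1$ for $|x|\le e^{-2\eps}$ and to $0$ for $|x|\ge e^{-\eps}$. Let $\bar v$ be associated to $\chi u$, and put
$$g:=-L\bar v,\qquad b_0:=\bar v_\nu-\bar v\quad\text{on }\p\cC .$$
Then $g$ is bounded and supported in $\{-1\le t\le0\}$, and $\bar v_\nu+\bar v=|b_0|$.

For each $a\in L^2(\p\cC)$ there is a unique $v\in H^1(\cC)$ with
$$Lv=g\quad\text{in }\cC,\qquad v_\nu+v=a\quad\text{on }\p\cC .$$
Indeed, the Fourier transform in $t$ leads to Robin problems for $\triangle_S+z(z+n-2)$ on $S^+$, with $z=m+i\xi$. They are uniformly coercive for large $|\xi|$. They have trivial kernel, for $\xi\ne0$ because $z(z+n-2)$ is not real, and for $\xi=0$ by Lemma \ref{sphere}.

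Set $b[a]:=v_\nu-v\in L^2(\p\cC)$. By Lemma \ref{carl} the difference $\tilde v$ of two such solutions has $\int_{\p\cC}\tilde v\tilde v_\nu\ge0$, which says that $a\mapsto b[a]$ is $1$-Lipschitz. So for $\kappa\in(0,1)$ the equation
$$a=\kappa\big(|b_0+b[a]|-|b_0|\big)$$
has a solution in $L^2(\p\cC)$. Let $v^\kappa$ be the corresponding function, and $b=b[a]$. Then
\begin{equation}\label{kap}
4v^\kappa v^\kappa_\nu=a^2-b^2\le-(1-\kappa^2)b^2 .
\end{equation}
In particular $v^\kappa$ is admissible. By \eqref{sup}, \eqref{vt} and \eqref{cacc}, along a sequence $\kappa\to1$ it converges to some $v$, weakly in $H^1_{loc}$ and locally uniformly in $t$ with values in $L^2(S^+)$. The limit satisfies $Lv=g$ and \eqref{sign}, $\|v(t)\|$ is bounded, and $v_t\in L^2(\cC)$.

The limits of $v(T+\cdot)$ as $T\to\pm\infty$ are therefore elements $y$ of $\cN_m\cup\cD_m$. For $T>0$, \eqref{I} gives $\min_{[T,T+\ell]}I\le C/\ell$ for $v^\kappa$, and hence for $v$. As $\ell$ is arbitrary, the limits at $+\infty$ have $\langle y,Jy\rangle\le0$, so they lie in $\cD_m$. In the same way the limits at $-\infty$ lie in $\cN_m$. In particular $v$ is admissible.

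The function $V^\kappa:=\bar v+v^\kappa$ solves $LV^\kappa=0$, and on $\p\cC$
$$V^\kappa_\nu+V^\kappa=\kappa|V^\kappa_\nu-V^\kappa|+(1-\kappa)|b_0|,\qquad V^\kappa_\nu-V^\kappa=b_0+b .$$
This implies, using the convexity of the square for the second inequality, that
$$2\,|\min(V^\kappa,V^\kappa_\nu)|\le(1-\kappa)|b|,\qquad4V^\kappa V^\kappa_\nu\le(1-\kappa)b_0^2 .$$
By \eqref{kap} and the $H^1_{loc}$ bound, $(1-\kappa)b^2$ is bounded in $L^1_{loc}$, so $(1-\kappa)b\to0$ in $L^2_{loc}$. Hence $V:=\bar v+v$ satisfies $V\ge0$ on $\p\cC$, $V_\nu\ge0$ weakly, and \eqref{sign}. These three conditions give the variational inequality of the thin obstacle problem. So the even function $U$ to which $V$ is associated is a solution in $\R^n\setminus\{0\}$.

Near the origin $U-u=O(|x|^m)$, and $U$ is in $H^1$ by \eqref{cacc}. Since a point has zero capacity, $U$ is a solution in $\R^n$. The behavior of $v$ at $\pm\infty$ shows that $U_m:=U$ has the required properties. By Step 1 it does not depend on $\chi$.

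\emph{Step 3: convergence.} In this step $C$ depends only on $n$. We have $\|g\|_{L^2}\le G:=C_{u,\eps}\,e^{2\eps m}$. Let
$$M:=\max_{[-1,3]}\|v\|,\qquad K:=M/G .$$
We claim that $K\le Cm^C$, and we may assume $K\ge1$. By \eqref{vt}, $\int_\cC v_t^2\le C\Theta\le CM^2/K$. So for $\ell=K^{1/3}$ we have $\|v(t)-v(0)\|\le CMK^{-1/3}$ on $[-1,\ell+2]$, and \eqref{I} gives $|I(0)|\le CmM^2K^{-1/3}$.

Let $y:=\int\phi(t)v(t)\,dt$, where $\phi\ge0$ is a fixed smooth function supported in $(1,2)$ with integral $1$. For $t>0$ we have $v=V$. Thus $y$ satisfies \eqref{y} with $h=\int(\phi'-\gamma\phi)v_t\,dt$, and
$$\|h\|\le CmMK^{-1/2},\qquad M^2-\|y\|^2+|\langle y,Jy\rangle|\le CmM^2K^{-1/3}.$$
The mean value inequality for $U^2$ on the balls $B_{|x|/(2m)}(x)$ gives $|y|\le Cm^{n/2}M$.

Let $y_o$ be the odd part of $y$ under $\theta'\mapsto-\theta'$, so that $\|y\|^2\le|\langle y,Jy\rangle|+2\|y_o\|^2$. Solve $\triangle_S\Phi+\mu\Phi=y_o$ among odd functions, with the Neumann condition if $m$ is even and the Dirichlet condition if $m$ is odd. As in the proof of Lemma \ref{carl}, degree $m$ does not occur in this class, and $\|\Phi\|\le\|y_o\|$. Elliptic estimates at scale $1/m$ give $\|\Phi\|_{C^1}\le Cm^CM$. By \eqref{zonal},
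$$\|y_o\|^2=\langle y,\triangle_S\Phi+\mu\Phi\rangle\le Cm^CM^2K^{-1/2}.$$
Altogether $M^2\le Cm^CM^2K^{-1/3}$, which proves the claim.

By the claim and \eqref{vt}, $\|v(t)\|\le Cm^CG(1+|t|)^{1/2}$ for all $t$. For $r\le e^{-2\eps}$ this gives
$$\|u-U_m\|_r\le C_{u,\eps,r}\,m^C(e^{2\eps}r)^m .$$
Since $(u-U_m)^2$ is subharmonic and $\eps$ is arbitrary, Theorem \ref{T3} follows.

\emph{Step 4: classification.} Let $p$ be as in Theorem \ref{T2}. Let $u$ be the harmonic polynomial on $\{x_n\ge0\}$ whose Cauchy data $(u,u_n)$ are $(p,0)$ if $p(0)>0$, and $(0,p)$ if $p(0)<0$. Its even extension is a solution near the origin. By Theorem \ref{T3}, applied in a small ball, it suffices to show that $U\in\cE_m$ has the expansion in Theorem \ref{T2} if and only if $U=U_m$.

Either property implies $(U+U_n)(0)=p(0)$. For $U_m$ with $m=1$ this uses that $|x_n|$ is not harmonic. If $p(0)>0$, it follows that $U-u$ is an even harmonic function near $0$, and both properties say that it is $O(|x|^m)$. If $p(0)<0$, then $U-u$ vanishes on the thin space near $0$. As no nonzero element of $\cD_m$ is harmonic in $\R^n$, both properties say that it is $O(|x|^{m+1})$.

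Finally, let $U\in\cE_m$ be nonzero. Its Cauchy data cannot vanish identically, and $UU_n=0$ on the thin space, so $U+U_n\ne0$ at some point of it. Near that point $U+U_n$ is analytic in $x'$. After a translation, $U$ corresponds to the Taylor polynomial of degree $m-1$ of this function. This proves Theorem \ref{T2}.

\begin{thebibliography}{ERW}

\bibitem[AC]{AC} I. Athanasopoulos, L. Caffarelli, \emph{Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI 310 (2004).

\bibitem[ACS]{ACS} I. Athanasopoulos, L. Caffarelli, S. Salsa, \emph{The structure of the free boundary for lower dimensional obstacle problems}, Amer. J. Math. 130 (2008).

\bibitem[CV]{CV} M. Carducci, B. Velichkov, \emph{An epiperimetric inequality for odd frequencies in the thin obstacle problem}, arXiv:2409.12110.

\bibitem[CSV]{CSV} M. Colombo, L. Spolaor, B. Velichkov, \emph{Direct epiperimetric inequalities for the thin obstacle problem and applications}, Comm. Pure Appl. Math. 73 (2020).

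\bibitem[EFW]{EFW} S. Eberle, A. Figalli, G. S. Weiss, \emph{Complete classification of global solutions to the obstacle problem}, Ann. of Math. 201 (2025).

\bibitem[ERW]{ERW} S. Eberle, X. Ros-Oton, G. S. Weiss, \emph{Characterizing compact coincidence sets in the thin obstacle problem and the obstacle problem for the fractional Laplacian}, arXiv:2006.12928.

\bibitem[EY]{EY} S. Eberle, H. Yu, \emph{Compact contact sets of sub-quadratic solutions to the thin obstacle problem}, arXiv:2304.03939.

\bibitem[Ei]{Ei} S. Eilertsen, \emph{On weighted fractional integral inequalities}, J. Funct. Anal. 185 (2001).

\bibitem[Fe]{Fe} X. Fern\'andez-Real, \emph{Existence of odd-frequency free boundary points in the Signorini problem}, arXiv:2611.34456.

\bibitem[FJ]{FJ} X. Fern\'andez-Real, Y. Jhaveri, \emph{On the singular set in the thin obstacle problem: higher order blow-ups and the very thin obstacle problem}, Anal. PDE 14 (2021).

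\bibitem[FY]{FY} X. Fern\'andez-Real, H. Yu, \emph{Global solutions to the thin obstacle problem with superquadratic growth}, arXiv:2504.21492.

\bibitem[FRS]{FRS} A. Figalli, X. Ros-Oton, J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).

\bibitem[FoS]{FoS} M. Focardi, E. Spadaro, \emph{On the measure and the structure of the free boundary of the lower dimensional obstacle problem}, Arch. Ration. Mech. Anal. 230 (2018).

\bibitem[FS1]{FS1} F. Franceschini, O. Savin, \emph{A note on the frequency gaps between integers in the thin obstacle problem}, arXiv:2412.13425.

\bibitem[FS2]{FS2} F. Franceschini, O. Savin, \emph{Solutions to the thin obstacle problem with non-2D frequency}, arXiv:2504.16486.

\bibitem[FSe]{FSe} F. Franceschini, J. Serra, \emph{Free boundary partial regularity in the thin obstacle problem}, Comm. Pure Appl. Math. 77 (2024).

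\bibitem[GP]{GP} N. Garofalo, A. Petrosyan, \emph{Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem}, Invent. Math. 177 (2009).

\bibitem[K]{K} S. Kitano, \emph{Ellipsoidal positivity sets for fractional obstacle problems with quadratic forcing}, arXiv:2609.00703.

\bibitem[Li]{Li} Z. Li, \emph{Unique continuation for Robin problems with non-smooth potentials}, arXiv:2304.04342.

\bibitem[Mi]{Mi} G. J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962).

\bibitem[SY1]{SY1} O. Savin, H. Yu, \emph{On the fine regularity of the singular set in the nonlinear obstacle problem}, Nonlinear Anal. 218 (2022), arXiv:2101.11759.

\bibitem[SY2]{SY2} O. Savin, H. Yu, \emph{Contact points with integer frequencies in the thin obstacle problem}, Comm. Pure Appl. Math. 76 (2023).

\bibitem[SY3]{SY3} O. Savin, H. Yu, \emph{Half-space solutions with $7/2$ frequency in the thin obstacle problem}, Arch. Ration. Mech. Anal. 246 (2022).

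\bibitem[Si]{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\end{thebibliography}

\end{document}
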